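\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\hamvf}{\mathsf{H}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\loops}{\mathcal{L}}
\newcommand{\data}{\mathcal{X}}
\newcommand{\growth}{\mathsf{e}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Tr}{Tr}
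\DeclareMathOperator{\supp}{supp}

\title[Rough Gutzwiller]{The critical regularity for the Gutzwiller trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how many derivatives the trace formulae of Gutzwiller and of Duistermaat--Guillemin require. We consider metrics and potentials of class $\CC^s$, $s>2$, in dimension $n$, and assume nothing about the structure of their singularities. The formula for nondegenerate closed orbits is always valid when $s>n-\frac12$. For geodesic flows, and at energies above the maximum of the potential, it is generically valid when $s>\frac{n+1}2$. Both exponents are sharp. Below them the closed orbits are overwhelmed by trajectories that return to their starting point with a different momentum.
\end{abstract}

\maketitle

\section{Introduction}

Let $E_{j,h}$ be the eigenvalues of the Schr\"odinger operator
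\begin{equation}\label{P}
P_h=-h^2\Delta_g+V
\end{equation}
on a closed connected manifold $X$ of dimension $n\geq2$. The oscillations of the spectrum near an energy $E$ are measured by
\[
g_\rho(E,h):=\sum_j\rho\Big(\frac{E-E_{j,h}}h\Big)=\frac1{2\pi}\Tr\int\hat\rho(t)e^{it(E-P_h)/h}\,dt,\qquad\hat\rho\in\CC_c^\infty((0,\infty)).
\]
When $g$ and $V$ are smooth and the closed classical orbits are nondegenerate, Gutzwiller's formula \cite{Gu}, proved in \cite{Me,PU,CRR}, states that $g_\rho=G_\rho+O(h)$, where
\begin{equation}\label{G}
G_\rho(E,h):=\frac1{2\pi}\sum_\gamma\hat\rho(T_\gamma)\,i^{-\sigma_\gamma}e^{iA_\gamma/h}\frac{T_\gamma^\sharp}{\abs{\det(I-\Pcal_\gamma)}^{1/2}}.
\end{equation}
The sum runs over closed orbits of energy $E$, iterates included. The orbit $\gamma$ has period $T_\gamma$, primitive period $T^\sharp_\gamma$, action $A_\gamma=\int_\gamma\xi\,dx$, linearized Poincar\'e map $\Pcal_\gamma$ and Maslov index $\sigma_\gamma$. The case $V=0$ is the wave trace formula of \cite{CdV,Ch,DG}.

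Two continuous derivatives of $g$ and $V$ suffice to define every term of \eqref{G}. It is natural to ask how many are needed for the formula to be \emph{true}. Wunsch, Yang and Zou \cite{WYZ} studied potentials whose only singularity is a jump of the $k_0$'th derivative across a hypersurface. They found that a nondegenerate closed orbit reflected $N$ times by the hypersurface adds a term of size $h^{k_0N}$, whatever the dimension. This might suggest that a fixed small number of derivatives is always enough. We show that it is not, and we find the critical exponents.

\emph{In summary, we prove the following} for coefficients of class $\CC^s$, $s>2$.
\begin{itemize}
\item The formula holds for \emph{all} such coefficients if $s>n-\frac12$. For every $s<n-\frac12$ there are counterexamples.
\item When $E>\max V$, it holds for an \emph{open dense} set of coefficients if $s>\frac{n+1}2$. For $s<\frac{n+1}2$ it \emph{fails for Baire generic} coefficients, as soon as the sum \eqref{G} has a nonzero term.
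\end{itemize}
In both cases of failure $g_\rho$ is unbounded as $h\to0$, while $G_\rho$ is bounded. Thus $\CC^{2+\ep}$ is always enough on a surface. In dimension three it is enough generically, but the critical exponent for all potentials is $5/2$. In dimension ten the formula is false for generic $\CC^5$ metrics.

The mechanism is the following. The part of $V$ with wavelength $h$ has size $h^s$, and it can change the momentum of a particle by an amount of order one. Hence any trajectory that returns to its initial \emph{position} can be closed up by a single scattering. Such loops come in families, generically of dimension $d=n$ and at worst of dimension $d=2n-2$. A family can interfere constructively, and it then contributes $h^{s-(d+1)/2}$.

We turn to precise statements. Throughout, $g$ and $V$ are real and belong to the H\"older class $\CC^s$ with $s>2$. Put $p=\abs\xi_g^2+V$, and fix $E$ such that $dp\neq0$ on $\Sigma=\{p=E\}$. The flow $\Phi_t$ of the Hamilton vector field $\hamvf_p$ is then $\CC^1$. We write $\pi:T^*X\to X$ for the projection, and fix a compact interval $J\subset(0,\infty)$ whose interior contains $\supp\hat\rho$.

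\begin{definition}
A \emph{loop} is a pair $(t,z)\in J\times\Sigma$ with $\pi\Phi_tz=\pi z$. It is \emph{closed} if $\Phi_tz=z$. It is \emph{transversal} if the map
\[
\RR\times\Sigma\ni(t,z)\longmapsto(\pi z,\pi\Phi_tz)\in X\times X
\]
is transverse to the diagonal at that point. The set of loops is denoted $\loops$.
\end{definition}

We use two dynamical conditions.
\begin{enumerate}
\item[(N)] Every closed orbit in $\Sigma$ with period in $J$ has $\det(I-\Pcal_\gamma)\neq0$.
\item[(T)] Every loop is transversal.
\end{enumerate}
Condition (N) is the hypothesis of the smooth theorem. The index $\sigma_\gamma\in\ZZ/4\ZZ$ of a nondegenerate orbit is a homotopy invariant of the linearized flow. It is therefore defined in our setting and stable under small $\CC^2$ perturbations; for geodesics it is the Morse index. Condition (T) makes $\loops$ an $n$-dimensional manifold. If $E>\max V$, the trajectories are reparametrized geodesics of the Jacobi metric $(E-V)g$, and a loop whose endpoints are not conjugate in that metric is transversal.

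Our first result is a Poisson relation. We write $O(h^{a-0})$ for a quantity that is $O(h^{a-\ep})$ for every $\ep>0$.

\begin{theorem}\label{thm:poisson}
Suppose that no closed orbit in $\Sigma$ has period in $J$. Then
\[
g_\rho(E,h)=O(h^{s-n+\frac12-0}).
\]
If moreover \textup{(T)} holds and $s\geq\frac{n+1}2$, then $g_\rho(E,h)=O(h^{s-\frac{n+1}2-0})$.
\end{theorem}

The second is the trace formula.

\begin{theorem}\label{thm:trace}
Assume \textup{(N)}. Let $s_*=\frac{n+1}2$ if \textup{(T)} holds, and $s_*=n-\frac12$ otherwise. If $s>\max(2,s_*)$, then
\[
g_\rho(E,h)=G_\rho(E,h)+O(h^{\mu-0}),\qquad\mu=\min\Big(\frac12,\ \frac{s-2}2,\ s-s_*\Big)>0.
\]
\end{theorem}

The next two theorems show that neither value of $s_*$ can be lowered. They are stated in terms of the growth exponent
\[
\growth_\rho:=\limsup_{h\to0}\frac{\log\abs{g_\rho(E,h)}}{\log(1/h)}.
\]

\begin{theorem}\label{thm:example}
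Let $n\geq3$ and $s>2$. On a flat $n$-torus there are $V\in\CC^s$, $E>\max V$, $J$ and $\rho$ such that no closed orbit has period in $J$, and
\[
\growth_\rho=n-\tfrac12-s.
\]
The same is true with $V=0$ and a conformally flat metric of class $\CC^s$.
\end{theorem}

For the generic statement we use the closure $c^s$ of $\CC^\infty$ in $\CC^s$, which equals $\CC^s$ when $s$ is an integer. Let $\data^s$ be either the space of potentials $V\in c^s$ with $\max V<E$, for a fixed smooth metric, or the space of metrics $g\in c^s$, with $V=0$ and $E>0$. We call its elements \emph{data}.

\begin{theorem}\label{thm:generic}
Let $s>2$. The data satisfying \textup{(N)} and \textup{(T)} form an open dense subset of $\data^s$. Let $\mathcal O$ be the open set of those among them that have a loop, closed or not, with $\hat\rho(t)\neq0$. On a residual subset of $\mathcal O$,
\[
\growth_\rho\geq\tfrac{n+1}2-s.
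\]
\end{theorem}

For the Laplacian, Theorem~\ref{thm:trace} takes the following familiar form.

\begin{corollary}\label{cor:DG}
Let $\lambda_j^2$ be the eigenvalues of $-\Delta_g$, and suppose that the hypotheses of Theorem~\ref{thm:trace} hold with $V=0$, $E=1$. If $\hat\varrho\in\CC_c^\infty$ is supported in the interior of $2J$, then
\[
\sum_j\varrho(\lambda-\lambda_j)=\frac1{2\pi}\sum_\gamma\hat\varrho(L_\gamma)\,i^{-\sigma_\gamma}e^{i\lambda L_\gamma}\frac{L^\sharp_\gamma}{\abs{\det(I-\Pcal_\gamma)}^{1/2}}+O(\lambda^{-\mu+0}),
\]
where $L_\gamma$ and $L_\gamma^\sharp$ are the length and primitive length of the closed geodesic $\gamma$. In particular, isospectral negatively curved metrics of class $\CC^s$, $s>\max(2,\frac{n+1}2)$, have the same set of lengths of closed geodesics.
\end{corollary}

We do not decide what happens at $s=s_*$ or at $s=2$. Theorems~\ref{thm:poisson} and~\ref{thm:trace} allow turning points, but we prove the genericity of (T) only for $E>\max V$.

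\section*{Related work}
The closest earlier result is \cite{WYZ}, which builds on the propagation theorems of Gannot--Wunsch \cite{GW}. It computes the small terms produced by a conormal singularity, and we do not recover those terms. The propagator is constructed there by matching WKB expansions at an interface, a method that is not available when the coefficients may be singular everywhere. For general H\"older coefficients much is known about the Weyl term, that is, about the trace near $t=0$; see Bronstein--Ivrii \cite{BI} and Mikkelsen \cite{Mi}. We know of no earlier determination of the regularity needed for the periodic orbit terms.

Several of our tools are borrowed. Smoothing the coefficients at scale $h^{1/2}$ and propagating wave packets is the method of Smith \cite{Sm} and Tataru \cite{Ta}, going back to C\'ordoba--Fefferman \cite{CF}. Computing the trace by composing short-time propagators is classical; see \cite{CdV2}. Moy \cite{Mo} has carried this out, for hyperbolic orbits, for small perturbations of a smooth Hamiltonian that vary on scales larger than $h^{1/2}$. Our Proposition~\ref{prop:main} is of the same kind. It is also well known that non-closed loops govern the \emph{local} density of states; see Bogomolny \cite{Bo} and Sogge--Zelditch \cite{SZ}.

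The new difficulty lies in the scales below $h^{1/2}$, on which the coefficients scatter wave packets. We treat them by one estimate, Proposition~\ref{prop:born}, which bounds every term of the Born series by the volume of a set of approximate loops. The lower bounds rest on the observation that the trace is essentially a polynomial of bounded degree in the strength of a perturbation of wavelength $h$. Its linear term therefore cannot be cancelled for all strengths.

\section*{Outline}
Section~\ref{sec:loops} estimates the volume of approximate loops. In Section~\ref{sec:mollified} we split the operator into a mollified part and a remainder, and describe how each acts on wave packets. Section~\ref{sec:born} bounds the traces that involve the remainder. Theorems~\ref{thm:poisson} and~\ref{thm:trace} are proved in Section~\ref{sec:trace}, and Theorems~\ref{thm:example} and~\ref{thm:generic} in Section~\ref{sec:failure}. The appendix contains the transversality arguments.

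\section{Dynamics of loops}\label{sec:loops}

Let $d$ denote fixed smooth Riemannian distances on $X$ and on $T^*X$. For $0<\ep\leq\kappa\leq C$ put
\[
\loops(\ep,\kappa)=\{(t,z)\in J\times\Sigma:\ d(\pi\Phi_tz,\pi z)\leq\ep,\ d(\Phi_tz,z)\leq\kappa\}.
\]
Let $v(\ep,\kappa)$ be the volume of this set for the product of $dt$ and Liouville measure.

\begin{proposition}\label{prop:volume}
Assume \textup{(N)}. There is $\kappa_0>0$ such that the following hold.
\begin{enumerate}
\item[(a)] $v(\ep,\kappa)\lesssim\ep^{n-1}\kappa^n+\mathbf 1_{\kappa\geq\kappa_0}\,\ep^2\log(2+1/\ep)$.
\item[(b)] Under \textup{(T)}, $v(\ep,\kappa)\lesssim\ep^n\kappa^{n-1}$.
\item[(c)] If there are no closed loops, then $v(\ep,\kappa)=0$ for $\kappa<\kappa_0$, and the first term in \textup{(a)} may be omitted.
\end{enumerate}
\end{proposition}

\begin{proof}
Only small $\ep$ matters. By compactness it suffices to estimate the volume in a small neighborhood of each loop $(t_0,z_0)$, $z_0=(x_0,\xi_0)$. If the loop is not closed, then $d(\Phi_tz,z)$ is bounded below on such a neighborhood, which therefore contributes only when $\kappa\geq\kappa_0$.

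\emph{Closed loops.} In local coordinates on $\Sigma$, the map $(t,z)\mapsto\Phi_tz-z\in\RR^{2n-1}$ has differential
\[
(\dot t,\dot z)\mapsto\dot t\,\hamvf_p+(d\Phi_{t_0}-I)\dot z,
\]
which is onto by (N). The restriction of $d\pi$ to $T_{z_0}\Sigma$ has rank $a=n$ if $\xi_0\neq0$, and $a=n-1$ if $\xi_0=0$. In particular the loop is transversal exactly when $\xi_0\neq0$. We may take $a$ of the coordinates to be components of $x$. Then $\loops(\ep,\kappa)$ lies locally in the preimage, under a $\CC^1$ submersion, of a box of volume $O(\ep^a\kappa^{2n-1-a})$.

\emph{Transversal loops.} Here $(t,z)\mapsto\pi\Phi_tz-\pi z$ is a submersion, so the local volume is $O(\ep^n)$. Together with the previous case this proves (b).

It remains to obtain the bound $\ep^2\log(1/\ep)$ near a loop with $\Phi_{t_0}z_0=(x_0,\xi_0')$, $\xi_0'\neq\xi_0$. Note that $\abs{\xi_0'}_g=\abs{\xi_0}_g$, so neither vanishes. Choose coordinates $x=(x_1,x')$ centered at $x_0$ with $\dot x_1>0$ at $z_0$, and let $Y$ be a small piece of $\Sigma\cap\{x_1=0\}$ around $z_0$. Parametrize $(t,z)$ by $y\in Y$, $a$ near $0$ and $b$ near $t_0$, through $z=\Phi_ay$ and $t=b-a$. We need the area of
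\[
Z_y=\{(a,b):\abs{\pi\Phi_by-\pi\Phi_ay}\leq C\ep\}.
\]

\emph{The case $\xi_0'\neq-\xi_0$.} The initial and final velocities are linearly independent. Hence $Z_y$ has area $O(\ep^2)$, uniformly in $y$.

\emph{The case $\xi_0'=-\xi_0$.} Let $\mathcal I(x,\xi)=(x,-\xi)$, so that $\Phi_t\mathcal I=\mathcal I\Phi_{-t}$. Let $b(y)$ be the time near $t_0$ at which the orbit of $y$ crosses $\{x_1=0\}$, and set
\[
\bar y=\mathcal I\Phi_{b(y)}y,\qquad\delta(y)=d(y,\bar y).
\]
Near $x_0$ the trajectory through $y$ is a graph $x'=f_y(x_1)$. These graphs solve one second-order equation with $\CC^1$ right side, and $(f_y(0),f_y'(0))$ are coordinates on $Y$. The final arc of the orbit of $y$ is the graph of $f_{\bar y}$. Thus $u=f_y-f_{\bar y}$ satisfies
\[
\abs{u''}\lesssim\abs u+\abs{u'},\qquad\abs{u(0)}+\abs{u'(0)}\asymp\delta(y).
\]
On a short fixed interval, either $\abs u\gtrsim\delta(y)$ throughout, or one component of $u'$ has constant sign and size $\gtrsim\delta(y)$. In both cases $\{\abs u\leq C\ep\}$ has measure $O(\ep/\delta(y))$. So $Z_y$ has area $O(\ep\min(1,\ep/\delta(y)))$.

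Finally, the midpoint $w=\Phi_{b(y)/2}y$ satisfies $\mathcal Iw=\Phi_{b(y)/2}\bar y$. Its momentum is therefore $O(\delta(y))$, and $w$ is within $O(\delta(y))$ of the $(n-1)$-dimensional manifold $\{\xi=0,\ V=E\}$. The projection along the flow from a neighborhood of $\Phi_{t_0/2}z_0$ to $\Sigma\cap\{x_1=0\}$ is Lipschitz and sends $w$ to $y$. Since $\dim Y=2n-2$, the set $\{y:\delta(y)\leq\delta\}$ has measure $O(\delta^{n-1})=O(\delta)$. Summing over dyadic $\delta\geq\ep$ gives $O(\ep^2\log(1/\ep))$.
\end{proof}

\section{The mollified propagator}\label{sec:mollified}

Fix $\nu\in(0,1)$ with $\nu\leq s-2$. For small $\beta>0$ put
\[
\eta=h^{\frac12-\beta},\qquad\text{so that}\quad h/\eta^2=h^{2\beta}\quad\text{and}\quad\eta^s\leq\eta^{2+\nu}\leq h^{1+\beta}.
\]
Constants may depend on $\beta$. We write $a\lessapprox b$ if $a\lesssim h^{-C_0\beta}b$ with $C_0$ \emph{independent of $\beta$}. At the end we let $\beta\to0$. For the standard semiclassical calculus we refer to \cite{DS,Zw}.

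\subsection{Decomposition of the operator}
Fix a smooth metric $g_*$, and use only charts in which $dv_{g_*}=dx$. Conjugation by $m=(dv_g/dv_{g_*})^{1/2}$ turns $P_h$ into the operator
\begin{equation}\label{conj}
P=hD_i\,g^{ij}\,hD_j+V+h^2q,\qquad q=m^{-1}\pa_i(g^{ij}\pa_jm)\in\CC^{s-2},
\end{equation}
on $L^2(X,dv_{g_*})$. Let $L=-h^2\Delta_{g_*}$, and let $H_h^{\pm1}$ carry the norms $\norm u_{\pm1}=\norm{(1+L)^{\pm1/2}u}$.

By convolving in charts with a kernel that has enough vanishing moments, we associate with a $\CC^s$ tensor $c$ smooth tensors $c^{(r)}$ such that
\begin{equation}\label{mollify}
\norm{c-c^{(r)}}_{\CC^j}\lesssim r^{s-j}\quad(j\leq s),\qquad\norm{c^{(r/2)}-c^{(r)}}_{\CC^j}\lesssim r^{s-j}\quad(\text{all }j).
\end{equation}
Apply this to $g^{ij}$ and $V$, and also to $q$, with $s-2$ in place of $s$. Call the resulting operator $P^{(r)}$. Set
\[
P_0=P^{(\eta)},\qquad U_0(t)=e^{-itP_0/h},\qquad W=P-P_0.
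\]
The coefficients, principal symbol and flow of $P_0$ are marked by an index $0$. On compact sets and for bounded times, $\Phi^0_t\to\Phi_t$ in $\CC^1$, and $d(\Phi_t^0z,\Phi_tz)\lesssim\eta^{s-1}$.

Let $\kappa$ range over the numbers $2^i\eta\leq1$, $i\geq0$, and let $\kappa_*$ be the largest of them. Then $W=\sum W_\kappa$, where
\[
W_\kappa=P^{(\eta^2/2\kappa)}-P^{(\eta^2/\kappa)}\quad(\kappa<\kappa_*),\qquad W_{\kappa_*}=P-P^{(\eta^2/\kappa_*)}.
\]
Since $h^2r^{s-2}\leq r^s$ for $r\geq h$, \eqref{mollify} gives
\begin{equation}\label{Wsize}
\norm{W_\kappa}_{H^1_h\to H^{-1}_h}\lesssim(\eta^2/\kappa)^s,\qquad\norm W_{H^1_h\to H^{-1}_h}\lesssim\eta^s.
\end{equation}
As we shall see, $\kappa$ bounds the momentum that $W_\kappa$ can transfer.

\subsection{Truncation of the perturbation}
When the metric is rough, $W$ is unbounded on $L^2$. We first remove its high-frequency part. Let $R_0$ be large. By a \emph{cutoff} we mean $\psi\in\CC_c^\infty(\RR;[0,1])$ with $\psi=1$ near $[0,R_0]$. We write $\psi_1\prec\psi_2$ if $\psi_2=1$ near $\supp\psi_1$. Fix a cutoff $\psi$ and put
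\[
\Lambda=\psi(L),\qquad B=\Lambda W\Lambda,\qquad B_\kappa=\Lambda W_\kappa\Lambda.
\]

\begin{proposition}\label{prop:truncate}
We have
\[
\Big|g_\rho(E,h)-\Tr\rho\Big(\frac{E-P_0-B}h\Big)\Big|\lessapprox h^{2s-n-1}.
\]
Moreover $\norm{(1-\Lambda)\rho((E-P_0)/h)}_\tr=O(h^\infty)$.
\end{proposition}

\begin{proof}
Consider $Q_\tau=P_0+B+\tau(W-B)$ for $0\leq\tau\leq1$. This is an analytic family of forms on $H^1$, with $Q_\tau\geq cL-C$. Hence it has $O(h^{-n})$ eigenvalues $\lambda\leq E+1$, and the others contribute $O(h^\infty)$ to the trace and to its $\tau$-derivative. We choose $R_0$ so that $Q_\tau-E-1\geq c'(1+L)$, with $c'>0$, on the spectral subspace $L\geq R_0$.

For cutoffs $\psi_1\prec\psi_2$ we have, as operators $H^1_h\to H^{-1}_h$,
\begin{equation}\label{offdiag}
(1-\psi_2(L))P_0\psi_1(L)=O(h^\infty),\qquad(1-\psi_2(L))W\psi_1(L)=O(\eta^{2s}).
\end{equation}
Indeed, the coefficients of $P_0$ and $W-W_{\kappa_*}$ lose at most $\eta^{-2}$ per derivative. Their compositions with $\psi_j(L)$ therefore have the usual local expansions, in powers of $h/\eta^2$. The term $W_{\kappa_*}$ is covered by \eqref{Wsize}. In the same way $[Q_\tau,\psi_2(L)]=O(h^{2\beta})$.

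Let $Q_\tau u=\lambda u$ with $\lambda\leq E+1$ and $\norm u=1$, so that $\norm u_1\lesssim1$. Put $u_j=(1-\psi_j(L))u$. Then
\[
c'\norm{u_2}_1^2\leq\ang{(Q_\tau-\lambda)u_2,u_2}=-\ang{[Q_\tau,\psi_2(L)](\psi_1(L)u+u_1),u_2}.
\]
By \eqref{offdiag}, and because $\Lambda$ commutes with $\psi_j(L)$, this gives $\norm{u_2}_1\lesssim\eta^{2s}+h^{2\beta}\norm{u_1}_1$. Iterating along a long chain of cutoffs, we get $\norm{(1-\psi_1(L))u}_1\lesssim\eta^{2s}$ for every cutoff $\psi_1$. For eigenfunctions of $P_0$ the same argument gives $O(h^\infty)$, which proves the last assertion.

Now take $\psi_1\prec\psi$. The derivative of an analytic eigenvalue branch is
\[
\ang{(W-B)u,u}=\operatorname{Re}\ang{W(1+\Lambda)u,(1-\Lambda)u}=\operatorname{Re}\ang{W(2\psi_1(L)u+(1+\Lambda)u_1),(1-\Lambda)u_1}.
\]
By \eqref{offdiag} this is $O(\eta^{4s})$. The $\tau$-derivative of the trace is thus $O(h^{-n-1}\eta^{4s})$.
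\end{proof}

\subsection{The short-time propagator}
Let $S$ be the class of $h$-dependent functions with $\abs{\pa^\gamma a}\lesssim\eta^{-\abs\gamma}$ for all $\gamma$. Let $S_k$ be the class of functions whose derivatives of order at most $k$ are bounded and whose derivatives of order $k+1$ lie in $\eta^{\nu-1}S$. All bounds are local. By \eqref{mollify}, $p_0\in S_2$ and $q_0\in S_0$.

By the chain rule, $S$, $S_0$ and $S_1$ are algebras that are stable under composition with $S_1$ maps. The inverse of an $S_1$ diffeomorphism with Jacobian bounded below is in $S_1$. Differentiating Hamilton's equations and using Gr\"onwall's inequality shows inductively that $(t,z)\mapsto\Phi^0_tz$ is in $S_1$.

Fix a compact subset $K$ of the cotangent bundle of a chart. There is $t_0>0$, depending only on $K$ and on the $\CC^2$ norms of the coefficients, such that the problem
\[
\pa_t\phi+p_0(x,\pa_x\phi)=0,\qquad\phi(0,x,\xi)=x\cdot\xi
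\]
is solved by characteristics near $K$ for $\abs t\leq t_0$. If $\Phi_t^0(y,\xi)=(x,\xi')$, then $\pa_x\phi=\xi'$, $\pa_\xi\phi=y$ and $\pa_t\phi=-p_0(y,\xi)$. Hence $\phi\in S_2$, and $\phi$ converges in $\CC^2$ as $h\to0$ to the corresponding function for $p$.

\begin{lemma}\label{lem:wkb}
Let $b\in S$, possibly depending on parameters, be supported where $(x,\xi)\in K$. For $\abs t\leq t_0$,
\[
U_0(t)(be^{ix\cdot\xi/h})=ae^{i\phi/h}+O_{L^2}(h^\infty),
\]
where $a\in S$ is supported on the characteristics issuing from $\supp b$. If $b$ is independent of $h$, then $a\in a_0+\eta^\nu S$, where $a_0\in S_0$ solves the first transport equation.
\end{lemma}

\begin{proof}
We have $e^{-i\phi/h}(hD_t+P_0)e^{i\phi/h}=-ih\mathcal T+h^2\mathcal D$, with
\[
\mathcal T=\pa_t+2g_0^{ij}(\pa_i\phi)\pa_j+\pa_j(g_0^{ij}\pa_i\phi),\qquad\mathcal D=-\pa_ig_0^{ij}\pa_j+q_0.
\]
Solve $\mathcal Ta_0=0$ with initial value $b$, and $\mathcal Ta_k=-i\mathcal Da_{k-1}$ with initial value $0$. The characteristics are given by $S_1$ maps, and the zeroth-order coefficient of $\mathcal T$ is in $S_0$. So solving these equations preserves $S$ and $S_0$. Since $\mathcal D:S\to\eta^{-2}S$, we get $h^ka_k\in h^{2\beta k}S$. If $b$ is independent of $h$, then $a_0\in S_0$ and $\mathcal Da_0\in\eta^{\nu-2}S$, so every term with $k\geq1$ gains a factor $\eta^\nu$. Asymptotic summation and Duhamel's formula finish the proof.
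\end{proof}

\subsection{Propagation of wave packets}
Choose real $\chi_j$, bounded in $S$ and with bounded overlap, such that $\sum\chi_j^2=1$. Each $\chi_j$ is to be supported in a cube of side $2\pi\eta$ and center $x_j$, lying in a fixed compact part of one of finitely many charts. For $\alpha=(j,\xi)$ with $\xi\in(h/\eta)\ZZ^n$, put
\[
e_\alpha=(2\pi\eta)^{-n/2}\chi_je^{ix\cdot\xi/h},\qquad z_\alpha=(x_j,\xi)\in T^*X.
\]
Parseval's identity on each cube gives $\sum\abs{\ang{u,e_\alpha}}^2=\norm u^2$. Consequently the operators
\[
\Pi_\Omega=\sum_{z_\alpha\in\Omega}\ang{\,\cdot\,,e_\alpha}e_\alpha,\qquad\Omega\subset T^*X,
\]
satisfy $0\leq\Pi_\Omega\leq\Pi_{T^*X}=I$, and $\Tr Q=\sum\ang{Qe_\alpha,e_\alpha}$ for $Q$ of trace class. In a compact region, a ball of radius $\eta$ contains $O(\eta^{2n}h^{-n})$ of the points $z_\alpha$. By nonstationary phase there is a compact set $K_\Lambda$ with
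\begin{equation}\label{KLambda}
\sum_{z_\alpha\notin K_\Lambda}\norm{\Lambda e_\alpha}_1=O(h^\infty).
\end{equation}

We say that $u$ \emph{lives in} $\Omega$ if $\sum_{z_\alpha\notin\Omega}\abs{\ang{u,e_\alpha}}^2=O(h^\infty)$. In that case $u=\Pi_\Omega u+O(h^\infty)$. A compact region contains only $O(h^{-n})$ of the $z_\alpha$, so statements such as (a) and (b) below may be composed any fixed number of times.

\begin{lemma}\label{lem:packets}
The following hold uniformly for $z_\alpha$ and $t$ in compact sets, and for all $\kappa$.
\begin{enumerate}
\item[(a)] $U_0(t)e_\alpha$ lives in $\{z:d(z,\Phi_tz_\alpha)\leq C\eta\}$.
\item[(b)] $B_\kappa e_\alpha$ lives in $\{z:d(\pi z,\pi z_\alpha)\leq C\eta,\ d(z,z_\alpha)\leq C\kappa\}$.
\item[(c)] There is $C_1$ such that if $d(z_\alpha,\Sigma)\geq C_1\eta$, then for every $N$ we can write $e_\alpha=(P_0-E)^N\tilde e+O(h^\infty)$ with $\norm{\tilde e}\lesssim\eta^{-N}$.
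\end{enumerate}
\end{lemma}

\begin{proof}
Consider a function
\begin{equation}\label{state}
u=\eta^{-n/2}ae^{i\phi/h},\qquad\phi\in S_2,\quad\abs{\pa^\gamma a}\lesssim(\kappa/\eta^2)^{\abs\gamma},
\end{equation}
with $a$ supported within $O(\eta)$ of a point $x_0$. Let $\alpha'=(j,\xi)$. Then $\ang{u,e_{\alpha'}}=0$ unless $d(x_j,x_0)\lesssim\eta$. If $D=\abs{d\phi(x_0)-\xi}$ exceeds a large multiple of $\kappa$, the phase of $\ang{u,e_{\alpha'}}$ has gradient at least $D/2$, and each integration by parts gains $h^{2\beta}\kappa/D$. So $u$ lives within $O(\eta)$ of $x_0$ in position, and within $O(\kappa)$ of $d\phi(x_0)$ in momentum.

With $\kappa=\eta$, this and Lemma~\ref{lem:wkb} prove (a) for short times. Since $\Phi_t$ is Lipschitz, (a) follows for bounded times by composition.

The operator $\Lambda$ preserves the form \eqref{state}, and the support, up to $O_{\CC^\infty}(h^\infty)$; we need this only for linear $\phi$, where it is the usual expansion in powers of $h\kappa/\eta^2$. By \eqref{mollify}, so does $W_\kappa$ when $\kappa<\kappa_*$. This proves (b) for such $\kappa$. For $\kappa_*$ the momentum restriction follows from \eqref{KLambda}. The position restriction holds because $W_{\kappa_*}$ is local and the kernel of $\Lambda$ is $O_{\CC^\infty}(h^\infty)$ at distance greater than $\eta$ from the diagonal.

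For (c), let $\alpha=(j,\xi)$. If $C_1$ is large, then $\abs{p_0(x,\xi)-E}\geq\eta$ on $\supp\chi_j$, and so $(p_0(x,\xi)-E)^{-1}\in\eta^{-1}S$ there. The operator $e^{-ix\cdot\xi/h}P_0e^{ix\cdot\xi/h}-p_0(x,\xi)$ is local and maps $S$ to $(h/\eta)S$. A Neumann series in powers of $h/\eta^2$ therefore inverts $P_0-E$ on such packets, at the cost of a factor $\eta^{-1}$. We apply it $N$ times.
\end{proof}

\section{Traces with multiple scatterings}\label{sec:born}

By \eqref{Wsize}, $\norm B\lesssim h^{1+\beta}$, and $B$ has rank $O(h^{-n})$. The Dyson series of $e^{-it(P_0+B)/h}$ can thus be cut off after finitely many terms, with an error in trace norm of any prescribed order. For every $M$ there is $k_M$ such that
\begin{equation}\label{dyson}
\Tr\rho\Big(\frac{E-P_0-B}h\Big)-\Tr\rho\Big(\frac{E-P_0}h\Big)=\frac1{2\pi}\sum_{k=1}^{k_M}(ih)^{-k}\sum_{\kappa_1,\dots,\kappa_k}I(\kappa_1,\dots,\kappa_k)+O(h^M),
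\end{equation}
where, with $T=t_0+\dots+t_k$,
\[
I(\kappa_1,\dots,\kappa_k)=\int_{t_j\geq0}\hat\rho(T)e^{iET/h}\Tr\big[U_0(t_k)B_{\kappa_k}\cdots B_{\kappa_1}U_0(t_0)\big]\,dt_0\cdots dt_k.
\]

The idea for estimating $I$ is to single out the strongest scattering. The others merely blur the classical flow. The trace is then carried by approximate loops, which the strongest scattering closes up.

\subsection{Counting states in a thin energy shell}
Choose $t_*>0$ so that $d(\Phi_\tau z,z)\gtrsim\abs\tau$ for $z$ near $\Sigma$ and $\abs\tau\leq2t_*$. For a large integer $N$, let $\varpi=\ang\cdot^{-N}*\abs\varphi^2$, where $0\neq\hat\varphi\in\CC_c^\infty((-t_*/2,t_*/2))$. Then $\varpi(\lambda)\asymp\ang\lambda^{-N}$, and $\hat\varpi$ is continuous and supported in $[-t_*,t_*]$. For $\eta\leq\ep\leq1$ put
\[
R=\varpi\big(\ep(P_0-E)/h\big).
\]
Let $\Omega^{\delta}$ denote the $\delta$-neighborhood of $\Omega$, and $\abs\cdot_\Sigma$ Liouville measure.

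\begin{lemma}\label{lem:count}
Given $M$, if $N$ is large enough then, for $\Omega\subset K_\Lambda$,
\[
\norm{R^2\Pi_\Omega}_\tr\lesssim\frac{\eta^2}{\ep h^n}\,\abs{\Omega^{C\ep}\cap\Sigma}_\Sigma+h^M.
\]
\end{lemma}

\begin{proof}
The operator $R$ is a superposition of the $U_0(\tau)$ with $\abs\tau\leq\ep t_*$. By Lemma~\ref{lem:packets}(a), $R\Pi_\Omega=\Pi_{\Omega'}R\Pi_\Omega+O_\tr(h^\infty)$, where $\Omega'=\Omega^{C\ep}$. Since $\Pi_\Omega^2\leq\Pi_{\Omega'}$ and $\Pi_{\Omega'}^2\leq\Pi_{\Omega'}$, we have, up to $O(h^\infty)$,
\[
\norm{R^2\Pi_\Omega}_\tr\leq\norm{R\Pi_{\Omega'}}_\HS\norm{R\Pi_\Omega}_\HS\leq\sum_{z_\alpha\in\Omega'}\norm{Re_\alpha}^2.
\]
If $d(z_\alpha,\Sigma)\geq C_1\eta$, Lemma~\ref{lem:packets}(c) gives $\norm{Re_\alpha}\lesssim(h/\ep\eta)^N\leq h^{2\beta N}$. These terms contribute $O(h^M)$. For the other terms we use
\[
\norm{Re_\alpha}^2\lesssim\ep^{-1}\int_{\abs\tau\leq2\ep t_*}\abs{\ang{U_0(\tau)e_\alpha,e_\alpha}}\,d\tau\lesssim\eta/\ep,
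\]
where the integrand is negligible for $\abs\tau\geq C\eta$ by Lemma~\ref{lem:packets}(a). After increasing $C$, the number of these terms is $O(h^{-n}\eta\,\abs{\Omega^{C\ep}\cap\Sigma}_\Sigma)$.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{prop:born}
Let $\kappa$ be the largest of $\kappa_1,\dots,\kappa_k$. Let $\ep$ be the largest of the remaining $k-1$, with $\ep=\eta$ if $k=1$. For every $M$,
\[
\abs{I(\kappa_1,\dots,\kappa_k)}\lesssim\Big(\prod_{j=1}^k\norm{B_{\kappa_j}}\Big)\frac{\eta^2}{\ep h^n}\,v(C\ep,C\kappa)+h^M.
\]
The constants may depend on $k$ and $M$.
\end{proposition}

\begin{proof}
Let $\vartheta\in\CC^\infty(\RR)$ vanish on $(-\infty,0]$ and be positive elsewhere. Insert the partition of unity $\vartheta(t_l)/\sum_j\vartheta(t_j)$, $0\leq l\leq k$, into the integral. In the $l$'th piece fix the $t_j$ with $j\neq l$, and write $t=t_l$. By cyclicity of the trace, we must bound
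\[
\int f(t)e^{iEt/h}\Tr[QU_0(t)]\,dt,
\]
where $f$ ranges over a bounded subset of $\CC_c^\infty(\RR)$. Here $Q$ is a product of the $B_{\kappa_j}$ and the other propagators, and we may arrange that its leftmost factor is one of the $B_{\kappa_j}$. Write $Q=Q_2B_\kappa Q_1$, and let $\tau_i$ be the total propagation time in $Q_i$. Then $t+\tau_1+\tau_2\in J$ on $\supp f$.

Split $f=\sum f_m$ by a partition of unity at scale $\ep$, and let
\[
F_m=\int f_m(t)e^{iEt/h}U_0(t)\,dt.
\]
For each nonzero $f_m$ choose $T_m\in\tau_1+\tau_2+\supp f_m$. Any interval of length $\ep$ contains $O(1)$ of the $T_m$. The operator $F_m$ is a function of $P_0$, bounded by $C_N\ep\ang{\ep(P_0-E)/h}^{-2N}$. Hence
\begin{equation}\label{FR}
\norm{F_mR^{-2}}\lesssim\ep.
\end{equation}

Next we localize $\Tr(QF_m)=\sum\ang{Q_2B_\kappa Q_1F_me_\alpha,e_\alpha}$. By \eqref{KLambda} only $z_\alpha\in K_\Lambda$ matter. Put $y=\Phi_{-\tau_2}z_\alpha$. All the factors $B_{\kappa_j}$ in $Q_1$ and $Q_2$ have $\kappa_j\leq\ep$. So by Lemma~\ref{lem:packets},
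\[
Q_1F_me_\alpha\text{ lives within }O(\ep)\text{ of }\Phi_{T_m}y,\qquad Q_2^*e_\alpha\text{ lives within }O(\ep)\text{ of }y.
\]
Applying Lemma~\ref{lem:packets}(b) to $B_\kappa$, we find that the $\alpha$'th term is negligible unless
\[
d(\pi\Phi_{T_m}y,\pi y)\leq C\ep,\qquad d(\Phi_{T_m}y,y)\leq C\kappa.
\]
Let $\Omega_m$ be the set of $z\in K_\Lambda$ for which $y=\Phi_{-\tau_2}z$ satisfies these two conditions. Then $\Tr(QF_m)=\Tr(QF_m\Pi_{\Omega_m})+O(h^\infty)$. By \eqref{FR} and Lemma~\ref{lem:count},
\[
\abs{\Tr(QF_m)}\lesssim\norm Q\,\eta^2h^{-n}\abs{\Omega_m^{C\ep}\cap\Sigma}_\Sigma+h^{M+1}.
\]
If $z\in\Omega_m^{C\ep}\cap\Sigma$, $T\in J$ and $\abs{T-T_m}\leq\ep$, then $(T,\Phi_{-\tau_2}z)\in\loops(C'\ep,C'\kappa)$. Since the flow preserves Liouville measure,
\[
\ep\sum_m\abs{\Omega_m^{C\ep}\cap\Sigma}_\Sigma\lesssim v(C'\ep,C'\kappa).
\]
Summing over $m$ and integrating over the bounded range of the other times proves the proposition.
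\end{proof}

\section{The trace formula}\label{sec:trace}

\subsection{The trace of the mollified operator}

\begin{proposition}\label{prop:main}
Under \textup{(N)},
\[
\Big|\Tr\rho\Big(\frac{E-P_0}h\Big)-G_\rho(E,h)\Big|\lessapprox h^{\nu/2}.
\]
If there are no closed loops, the trace is $O(h^\infty)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:truncate} we may insert $\Lambda$ in the trace. If $\tilde\Lambda=\tilde\psi(L)$ for a cutoff equal to $1$ on a large enough interval, Lemma~\ref{lem:packets}(a) gives
\[
U_0(t)\Lambda=\big(U_0(t/N)\tilde\Lambda\big)^{N-1}U_0(t/N)\Lambda+O_\tr(h^\infty).
\]
Up to negligible errors, $\Lambda$ and $\tilde\Lambda$ are finite sums of operators with kernels
\[
(2\pi h)^{-n}\int e^{i(x-y)\cdot\xi/h}b(x,y,\xi)\,d\xi,
\]
where $b$ is a classical symbol compactly supported over a chart. Choose $N\geq2$, independent of $\beta$, so that Lemma~\ref{lem:wkb} applies for times $t/N$, $t\in J$. The errors in that lemma give operators that are negligible in Hilbert--Schmidt norm, and there are at least two factors. So the trace is, up to $O(h^\infty)$, a finite sum of integrals
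\begin{equation}\label{bigint}
(2\pi h)^{-nN}\int e^{i\Psi/h}a\,dt\,dx\,d\xi,\qquad\Psi=Et+\sum_{j=1}^N\big(\phi_j(t/N,x_{j+1},\xi_j)-x_j\cdot\xi_j\big).
\end{equation}
Here $x_{N+1}=x_1$, and each summand of $\Psi$ is written in its own chart. We have $a\in a_0+\eta^\nu S$ with $a_0\in S_0$. The phase $\Psi\in S_2$ converges in $\CC^2$ to the phase built from $p$.

Put $z_j=(x_j,\xi_j)$. The critical point equations of $\Psi$ are $z_{j+1}=\Phi^0_{t/N}z_j$ and $p_0(z_1)=E$. Thus the critical points are the closed loops of $p_0$, and the critical value is the action. Linearizing these equations identifies the kernel of the Hessian with
\[
\{(\dot t,\dot z):\ dp_0(\dot z)=0,\ d\Phi^0_t\dot z+\dot t\,\hamvf_{p_0}=\dot z\}.
\]
By (N) this is the line spanned by $(0,\hamvf_{p_0})$, both for small $h$ and for the limiting phase. Outside a fixed neighborhood of the limiting critical set, $\abs{\nabla\Psi}\gtrsim1$, and the integral is $O(h^\infty)$. This proves the last assertion.

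Near the limiting critical set, use a fine partition of unity independent of $h$. On each piece choose linear coordinates $(\sigma,u)\in\RR\times\RR^{2nN}$ such that $\pa_u^2\Psi$ is close to a constant invertible matrix. The closed orbits of $p$ continue to closed orbits of $p_0$. These give a curve $u=u(\sigma)$ of critical points, and $\abs{\pa_u\Psi}\gtrsim\abs{u-u(\sigma)}$.

In the region $\abs{u-u(\sigma)}\geq\eta$, each integration by parts in $u$ gains $h/\eta^2$. In the region $\abs{u-u(\sigma)}\leq2\eta$, we replace $\Psi$ by its quadratic Taylor polynomial in $u$, and $a$ by $a_0(\sigma,u(\sigma))$. The errors are $O(\eta^{2+\nu})$ and $O(\eta^\nu)$ respectively. The piece of \eqref{bigint} therefore equals
\[
\int e^{i\Psi/h}e^{\frac{i\pi}4\operatorname{sgn}\pa_u^2\Psi}\abs{\det\pa_u^2\Psi}^{-1/2}a_0\Big|_{u=u(\sigma)}\,d\sigma+O\big((\eta^2/h)^{nN+1}\eta^\nu\big),
\]
and the remainder is $\lessapprox h^{\nu/2}$.

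The main terms add up to a sum $\sum c_\gamma e^{iA_\gamma/h}$ over closed orbits of $p_0$, in which $c_\gamma$ and $A_\gamma$ depend on $h$ only through $p_0$. To identify it, freeze $\eta$ and let the semiclassical parameter tend to zero on its own. The coefficients are then smooth and fixed, and the subprincipal symbol vanishes. Ordinary stationary phase in \eqref{bigint} shows that this sum is the trace up to $O(h)$. So is the Gutzwiller sum $G^0_\rho$ of $p_0$, by the smooth theorem. Two finite exponential sums in $1/h$ whose difference tends to zero are identical. Hence the main terms add up to exactly $G_\rho^0$.

It remains to compare $G_\rho^0$ with $G_\rho$. Continue each orbit along the family $p+\tau(p_0-p)$ at fixed energy. By \eqref{mollify}, its period and Poincar\'e map change by $O(\eta^\nu)$, and its Maslov index does not change. The action satisfies
\[
\pa_\tau A_\gamma=-\int_\gamma(p_0-p)\,dt=O(\eta^{2+\nu}).
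\]
So $\abs{G_\rho^0-G_\rho}\lesssim\eta^{2+\nu}/h\lessapprox h^{\nu/2}$.
\end{proof}

\subsection{Summation of the Born series}

\begin{proof}[Proof of Theorems~\ref{thm:poisson} and~\ref{thm:trace}]
By Propositions~\ref{prop:truncate} and~\ref{prop:main}, it remains to bound the right side of \eqref{dyson}. Its number of terms is at most a power of $\log(1/h)$. By \eqref{Wsize},
\[
h^{-1}\norm{B_\kappa}\lesssim1\qquad\text{and}\qquad h^{-1}\norm{B_\kappa}\lessapprox h^{s-1}\kappa^{-s}.
\]
In Proposition~\ref{prop:born} we use the second bound for the two largest indices, and the first for all others. Up to $O(h^M)$ this gives
\begin{equation}\label{term}
h^{-k}\abs I\lessapprox h^{s-n}\kappa^{-s}\ep^{-1}v(C\ep,C\kappa)\cdot\begin{cases}1,&k=1\ (\ep=\eta),\\h^{s-1}\ep^{-s},&k\geq2.\end{cases}
\end{equation}
Up to a logarithm, Proposition~\ref{prop:volume} bounds $v$ by terms $\ep^a\kappa^{2n-1-a}$. Each such term makes \eqref{term} a monomial in $(\ep,\kappa)$. Its maximum over $\eta\leq\ep\leq\kappa\leq1$ is attained at one of the corners $(\eta,\eta)$, $(\eta,1)$, $(1,1)$, the last of which occurs only for $k\geq2$. The three values are respectively $\lessapprox$
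\begin{equation}\label{corners}
h^{\frac{s-2}2},\qquad h^{s-n+\frac{a-1}2},\qquad h^{2s-n-1}.
\end{equation}
The third is also the error in Proposition~\ref{prop:truncate}. If there are no closed loops, only $\kappa\gtrsim1$ contributes, and the first is absent.

Under (T) we have $a=n$. The second exponent in \eqref{corners} is then $s-\frac{n+1}2$, and the third is twice that number.

In general there is a term with $a=2$ and, if there are closed loops, a term with $a=n-1$. For $a=2$ the second exponent is $s-n+\frac12$, which is less than $2s-n-1$. For $a=n-1$ it is $s-\frac{n+2}2$. This is at least $s-n+\frac12$ when $n\geq3$, and at least $\frac{s-2}2$ when $n=2$.

Both theorems follow, since $\beta$ may be taken arbitrarily small and $\nu$ arbitrarily close to $\min(1,s-2)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DG}]
Put $h=1/\lambda$ and $y_j=(1-h^2\lambda_j^2)/h$. Eigenvalues with $\abs{hy_j}\geq\frac12$ contribute $O(h^\infty)$. For the others, $\lambda-\lambda_j=(1-\sqrt{1-hy_j})/h$, and Taylor's formula gives
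\[
\varrho(\lambda-\lambda_j)=\sum_{k=0}^nh^k\rho_k(y_j)+O(h^{n+1}).
\]
Here $\rho_0(y)=\varrho(y/2)$, and each $\rho_k$ is a combination of derivatives of $\rho_0$ with polynomial coefficients. So all the $\hat\rho_k$ are supported inside $J$. Apply Theorem~\ref{thm:trace} to each, with $A_\gamma=L_\gamma=2T_\gamma$.

In negative curvature there are no conjugate points, and closed geodesics are hyperbolic with $\sigma_\gamma=0$. Thus (N) and (T) hold for every $J$. For isospectral metrics the two exponential sums differ by $o(1)$, so they are identical. For $\hat\varrho\geq0$ their coefficients are nonnegative, and hence the sets of lengths agree.
\end{proof}

\section{Failure below the critical exponents}\label{sec:failure}

In this section $E>\max V$. Given smooth data and a real smooth function $w$, we consider the family $(g,V+\tau w)$ when working with potentials, and the family $(e^{2\tau w}g,0)$ when working with metrics. Let $F(\tau)$ be the corresponding value of $g_\rho(E,h)$. We take $w=w_h$ with
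\begin{equation}\label{w}
\norm{w_h}_{\CC^j}\lesssim h^{s-j}\quad\text{for all }j.
\end{equation}
By interpolation $w_h$ is bounded in $\CC^s$. The perturbed data therefore lie within $O(\abs\tau)$ of the original data in $\CC^s$, uniformly in $h$.

\subsection{Reduction to the first variation}

\begin{lemma}\label{lem:poly}
For every $\tau_0\in(0,1]$ and every $M$, $\abs{F'(0)}\lesssim\sup_{\abs\tau\leq\tau_0}\abs{F(\tau)}+h^M$.
\end{lemma}

\begin{proof}
Let $Q_\tau$ be the operator \eqref{conj} of the perturbed data. By \eqref{w}, $\pa_\tau^jQ_\tau=O(h^{js})$ as an operator $H^1_h\to H_h^{-1}$. Let $\chi\in\CC_c^\infty$ equal $1$ near $E$, and let $C$ be large. Up to errors that are $O(h^\infty)$ together with their first $\tau$-derivatives, the Helffer--Sj\"ostrand formula \cite[Chapter~8]{DS} gives
\[
F(\tau)=\frac1\pi\int\bar\pa\tilde f(z)\Tr\big[(Q_\tau-z)^{-1}(Q_\tau+C)^{-n}\big]\,d^2z.
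\]
Here $\tilde f$ is an almost analytic extension of $\chi(\lambda)(\lambda+C)^n\rho((E-\lambda)/h)$. Constructing it in the variable $(\lambda-E)/h$, we may take it to have bounded support, with $\int\abs{\bar\pa\tilde f}\abs{\operatorname{Im}z}^{-k-1}d^2z\lesssim h^{-k}$ for all $k$.

The $k$'th $\tau$-derivative of the operator in brackets is a sum of products of $n+1$ operators $L^2\to H^1_h$. The product of their norms is $O(h^{ks}\abs{\operatorname{Im}z}^{-k-1})$. The inclusion $H^1_h\to L^2$ has norm $O(h^{-n/(n+1)})$ in the Schatten class of order $n+1$. So the $k$'th derivative of the integral is $O(h^{k(s-1)-n})$, which is $O(h^M)$ for a fixed large $k$.

Thus $F$ and $F'$ agree up to $O(h^M)$ with a polynomial of degree less than $k$ and its derivative. The lemma follows from the equivalence of norms on the space of such polynomials.
\end{proof}

\begin{proposition}\label{prop:baire}
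Let $\data\subset\data^s$ be a Baire space in the $\CC^s$ topology, and let $b\in\RR$. Suppose that for a dense set of smooth data in $\data$ there is $w_h$ satisfying \eqref{w} such that the perturbed data stay in $\data$ for small $\tau$, uniformly in $h$, and
\[
\limsup_{h\to0}h^b\abs{F'(0)}>0.
\]
Then $\growth_\rho\geq b$ on a residual subset of $\data$.
\end{proposition}

\begin{proof}
For fixed $h$, $g_\rho$ depends continuously on the data. So for each $m\geq1$ the set
\[
\{\abs{g_\rho(E,h)}\leq h^{-b+1/m}\text{ for all }h\leq1/m\}
\]
is closed in $\data$. If it had an interior point, it would contain a ball around one of the given smooth data. Lemma~\ref{lem:poly} would then give $F'(0)=O(h^{-b+1/m})$, a contradiction. These sets are therefore nowhere dense, and their union contains $\{\growth_\rho<b\}$.
\end{proof}

\subsection{The local density of states}
For smooth data with real orthonormal eigenfunctions $u_j$, put
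\[
D_f(x)=\sum_jf\Big(\frac{E-E_{j,h}}h\Big)u_j(x)^2.
\]
In the case of potentials, $F'(0)=-h^{-1}\int wD_{\rho'}\,dv_g$. In the case of metrics, differentiating the Rayleigh quotient shows that the eigenvalue branches have derivatives $\int(\frac{n-2}2h^2\Delta_gw-2E_{j,h}w)u_j^2\,dv_g$. Hence
\[
F'(0)=h^{-1}\int\big(2Ew-\tfrac{n-2}2h^2\Delta_gw\big)D_{\rho'}\,dv_g-2\int wD_{y\rho'}\,dv_g,
\]
where $y\rho'$ denotes the function $y\mapsto y\rho'(y)$. Both expressions are linear in $w$. To bound them from below we may use a complex $w$, and then pass to its real or imaginary part. We take $w=h^s\chi e^{-iA/h}$ with fixed smooth functions $\chi$ and $A$, where $A$ is real. Then \eqref{w} holds, and
\begin{equation}\label{variation}
F'(0)=h^{s-1}\int\big(\mathsf m\chi+O_{\CC^\infty}(h)\big)e^{-iA/h}D_{\rho'}\,dv_g+O\Big(h^s\Big|\int\chi e^{-iA/h}D_{y\rho'}\,dv_g\Big|\Big),
\end{equation}
with all integrands supported in $\supp\chi$. Here $\mathsf m=-1$ for potentials, and $\mathsf m=2E+\frac{n-2}2\abs{dA}_g^2$ for metrics. In either case $\mathsf m$ has a fixed sign.

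We recall the structure of the kernel of $f((E-P_h)/h)$ for smooth data and $\supp\hat f\subset\supp\hat\rho$; see \cite{Me,PU}. Up to $O(h^\infty)$ it is a finite sum of integrals
\begin{equation}\label{FIO}
h^{-\frac{n-1}2-\frac N2}\int e^{i\varphi(x,y,\theta)/h}a(x,y,\theta;h)\,d\theta,\qquad\theta\in\RR^N,
\end{equation}
with classical amplitudes, the time $t$ being one of the variables $\theta$. The critical points in $\theta$ correspond to trajectories $\Phi_t(y,\xi)=(x,\xi')$ in $\Sigma$. At such a point $\varphi$ is the action, $\pa_x\varphi=\xi'$ and $\pa_y\varphi=-\xi$. The kernel of $\pa_\theta^2\varphi$ is isomorphic to the space of normal Jacobi fields vanishing at both ends. The principal symbol is $\hat f(t)$ times a positive half-density times a Maslov factor. Note that $\widehat{\rho'}(t)=it\hat\rho(t)$.

\subsection{Generic data}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
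The first assertion is Lemma~\ref{lem:dense}. The set $\mathcal O$ is open because transversal loops persist. By Proposition~\ref{prop:baire}, it suffices to construct $w_h$, with $b=\frac{n+1}2-s$, for the smooth data and the point $x_0$ given by Lemma~\ref{lem:basepoint}.

Stationary phase in \eqref{FIO} shows that near $(x_0,x_0)$ the kernel of $\rho'((E-P_h)/h)$ is
\[
h^{-\frac{n-1}2}\Big(\sum_\ell a_\ell(x,y)e^{iA_\ell(x,y)/h}+O(h)\Big).
\]
The sum is over the loops at $x_0$ with time in $\supp\hat\rho$, and $a_\ell(x_0,x_0)\neq0$ if $\hat\rho(t_\ell)\neq0$. Likewise $D_{y\rho'}=O(h^{-(n-1)/2})$ near $x_0$.

Since $x_0$ lies on no closed orbit of period at most $\max J$, different loops have different pairs of initial and final momenta. So the phases $A_\ell$ have different differentials, and each $a_\ell$ is determined by the kernel. The kernel is symmetric, because $P_h$ is real. Consequently a loop $\ell$ and its reverse $\bar\ell$ have the same amplitude and phase on the diagonal. They are distinct loops, as there are no turning points.

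Fix $\ell_1$ with $\hat\rho(t_{\ell_1})\neq0$, and restrict all functions to the diagonal. Take $\chi_0\geq0$ with $\chi_0(x_0)>0$, and with support so small that $A_\ell\neq A_{\ell_1}$ on it for $\ell\neq\ell_1,\bar\ell_1$. Put $A=A_{\ell_1}$ and $\chi=\chi_0\overline{a_{\ell_1}}$. By \eqref{variation},
\[
h^{\frac{n+1}2-s}F'(0)=2\int\mathsf m\chi_0\abs{a_{\ell_1}}^2dv_g+\sum_{\ell\neq\ell_1,\bar\ell_1}\int\mathsf m\chi a_\ell e^{i(A_\ell-A)/h}dv_g+O(h).
\]
The first term is a nonzero constant. The average of the second over $1/h\in[\lambda,2\lambda]$ is $O(1/\lambda)$. So the left side does not tend to zero.
\end{proof}

\subsection{A rounded cone}
With rotational symmetry there is a whole sphere of loops at each point, and this gains a further factor $h^{-(n-2)/2}$.

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Let $X=(\RR/4\ZZ)^n$ and $E=1$. A positive function $\omega$ determines the data $(dx^2,1-\omega)$ and the data $(\omega\,dx^2,0)$. Both have Jacobi metric $\omega\,dx^2$, and we treat them together.

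Start from a fixed smooth positive function on $X\setminus\{0\}$ that equals $r^{-4/3}$ for $r=\abs x\leq1$. For small $r_0$, replace it in the unit ball by $m(r)^{-4/3}$. Here $m$ is smooth, convex, constant and positive near $0$, and equal to $r$ for $r\geq r_0/100$. Call the result $\omega_0$. Since $rm'\leq m$, we have $\pa_r(r^2\omega_0)>0$ for $0<r\leq1$. So the spheres about the origin are strictly convex, and $r$ has no local maximum along a trajectory in the open unit ball. Every closed orbit must therefore leave that ball. Its period is then bounded below independently of $r_0$, and so is the time needed to travel from $r=2r_0$ to $r=1$.

In the variable $\varrho=3r^{1/3}$, the Jacobi metric on $r_0/100\leq r\leq1$ is the cone metric
\[
d\varrho^2+(\varrho/3)^2g_{S^{n-1}}.
\]
Each plane through the origin is totally geodesic, and unrolls to a flat sector of angle $2\pi/3$. The chord joining the two points of radius $\varrho$ on the sides of the sector is a loop. It is not radial, and it has no conjugate points within the plane. Its smallest radius is $\varrho/2$, which corresponds to $r/8$. Let $T$ be the time taken by the loop based at $r=r_0$. As $T\to0$ with $r_0$, we may fix $r_0$ so that $2T$ is less than the two lower bounds above. Let $J=[T/2,2T]$, and take $\hat\rho\geq0$ with $\hat\rho(T)>0$.

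Consider the $\CC^s$ closure of the smooth radial functions supported in $r_0/2\leq r\leq2r_0$. Let $\data$ consist of the data for which $\omega-\omega_0$ lies in a small open ball of that space. The convexity and the two lower bounds persist on $\data$, so no closed orbit has period in $J$. The planar loops also persist, by the implicit function theorem, for base points in a thin annulus about $r=r_0$.

Take smooth data in $\data$ and $x$ in this annulus. Rotating the planar loop about the axis through $x$ gives a family of loops parametrized by $S^{n-2}$. They have a common action $A(x)$, which is radial, and they satisfy $\xi'-\xi=dA(x)\neq0$. A normal Jacobi field that vanishes at both ends has no component in the plane. These fields thus form a space of dimension $n-2$, which is the tangent space to the family. Hence the family is a nondegenerate critical manifold for the $\theta$-integration in \eqref{FIO} at $y=x$.

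No other loop at $x$ has $\xi'-\xi=dA(x)$. Indeed, this equation and $\abs{\xi'}=\abs\xi$ determine the radial component of $\xi$, so $\xi$ is the initial momentum of a member of the family. After its first return to $x$, that trajectory moves outward for a time longer than $2T$.

Let $\chi\geq0$ be radial, nonzero and supported in the annulus. The phase $\varphi(x,x,\theta)-A(x)$ is stationary only at loops with $\xi'-\xi=dA(x)$. So only our family contributes to the integrals in \eqref{variation}. Stationary phase along a critical manifold of dimension $n-2$ in $\theta$ gives
\[
F'(0)=h^{s-1}h^{-\frac{n-1}2-\frac{n-2}2}\big(c+O(h)\big).
\]
The constant $c$ is the integral, over all these loops, of $it\hat\rho(t)\mathsf m\chi$ against a nowhere vanishing density whose argument is locally constant. Since $n\geq3$, the manifold of loops is connected, and so $c\neq0$.

Proposition~\ref{prop:baire} now gives $\growth_\rho\geq n-\frac12-s$ on a residual subset of $\data$. Theorem~\ref{thm:poisson} gives the opposite inequality.
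\end{proof}

\appendix

\section{Generic properties of loops}

Here $E>\max V$, and geometric notions refer to the Jacobi metric $\tilde g=(E-V)g$. A conformal change $\tilde g\mapsto e^{2f}\tilde g$ can be realized in either of the spaces $\data^s$. We identify the energy surfaces of nearby data by radial projection in the fibers.

We use Bernard's form of the bumpy metric theorem \cite[Theorem~1]{Be}: if $H$ is a smooth Hamiltonian with positive definite fiberwise Hessian, then for a residual set of $u\in\CC^\infty(X)$ all closed orbits of $H+u$ on a given energy level, iterates included, are nondegenerate. Adding a small potential changes $\tilde g$ conformally, and nondegeneracy depends only on $\tilde g$. So in both spaces, smooth data with only nondegenerate closed orbits are dense.

\begin{lemma}\label{lem:dense}
The data satisfying \textup{(N)} and \textup{(T)} form an open dense subset of $\data^s$.
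\end{lemma}

\begin{proof}
Openness follows from compactness of $J\times\Sigma$, since the flow depends continuously in $\CC^1$ on the data in $\CC^2$. For density, start from smooth data satisfying (N). The closed loops are transversal, as noted in the proof of Proposition~\ref{prop:volume}. We show that at a non-closed loop, variations of $t$ and of the conformal factor $f$ move the final point in every direction while the initial point and direction stay fixed. By compactness, a finite-dimensional space of functions $f$ then makes the total map transverse to the diagonal. The parametric transversality theorem gives (T) for arbitrarily small $f$.

Parametrize the loop by arclength on $[0,l]$, and let $\zeta$ be orthogonal to all the variations of the final point. Varying $t$ shows that $\zeta$ is normal to the loop. The normal variation $Z$ produced by $f$ solves the Jacobi equation with right side $(\nabla f)^\perp$ and zero initial data. Let $Y$ be the normal Jacobi field with $Y(l)=0$ and $Y'(l)=\zeta$. Green's identity gives
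\[
\int_0^l\ang{\nabla f,Y}=-\ang{Z(l),\zeta}=0\quad\text{for all }f.
\]
The image of the loop is an embedded curve away from finitely many points, and along an embedded arc the normal gradient of $f$ is arbitrary. If some arc is traversed only once, then $Y$ vanishes on it, and so $\zeta=0$.

Otherwise the loop lies on a closed geodesic of primitive length $l_0$, and $l=kl_0+l'$ with $k\geq1$ and $0<l'<l_0$. We sum over the passages, as in \cite{BJP}. The Jacobi field $\sum_{i=0}^kY(\cdot+il_0)$ vanishes on a subinterval of $(0,l')$, and the Jacobi field $\sum_{i=0}^{k-1}Y(\cdot+il_0)$ vanishes on a subinterval of $(l',l_0)$. Both vanish identically, and subtracting them gives $Y=0$ again.
\end{proof}

\begin{lemma}\label{lem:basepoint}
A dense set of smooth data in $\mathcal O$ admit a point $x_0$, lying on no closed orbit of period at most $\max J$, with the following properties. The loops at $x_0$ with $t\in\supp\hat\rho$ have non-conjugate endpoints, and so are finite in number. At least one of them has $\hat\rho(t)\neq0$. Two of them have the same action only if they are equal or reverse to each other.
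\end{lemma}

\begin{proof}
Start from smooth data in $\mathcal O$ and a loop with $\hat\rho(t)\neq0$. Let $f\geq0$ be supported near an embedded arc of its image, and equal there to a cutoff times the squared distance to the arc. The loop remains a loop for $e^{2\tau f}\tilde g$, with the same time. Its index form increases by $\tau\int\operatorname{Hess}f(Y,Y)$, which is positive definite on the null space of the original form. So for small $\tau>0$ its endpoints are not conjugate. By the implicit function theorem, there is now an open set $U\subset X$ such that, for all nearby data, each point of $U$ carries a loop with $\hat\rho(t)\neq0$.

Perturb again, staying in $\mathcal O$, so that all closed orbits are nondegenerate. Only finitely many then have period at most $\max J$. By (T) and Sard's theorem we can choose $x_0\in U$ that lies on none of them and is a regular value of the projection $\loops\to X$. The kernel of the differential of this projection is the space of normal Jacobi fields vanishing at both ends. So the loops at $x_0$ have non-conjugate endpoints.

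These properties are stable under perturbation. Under $\tilde g\mapsto e^{2\tau f}\tilde g$, the action of a loop $\ell$ at $x_0$, which is its length, has derivative $\int_\ell f$. By the choice of $x_0$, the lift of $\ell$ to the projectivized tangent bundle is an embedded arc, and this arc is determined by the image of $\ell$. So the functionals $f\mapsto\int_\ell f$ of two loops differ unless the loops are equal or reverse to each other. Taking $f$ outside finitely many hyperplanes, and $\tau\neq0$ small, separates the actions.
\end{proof}

\end{document}
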